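\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\left\lvert {#1} \right\rvert}
\newcommand{\norm}[1]{\left\lVert {#1} \right\rVert}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\bH}{{\mathbb{H}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\sP}{{\mathcal{P}}}
\newcommand{\sH}{{\mathcal{H}}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ngt}{\operatorname{neg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}


\title[Hermitian forms and CR transversality]
{Restrictions of Hermitian forms and the Baouendi--Huang transversality conjecture}
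\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By restricting to the planes contained in a hyperquadric, we show that the
number of negative eigenvalues of a Hermitian form vanishing on a
Levi-nondegenerate, Levi-indefinite hypersurface controls the leading part of
the form.  We apply this fact to the conjecture of Baouendi and Huang that a
holomorphic mapping between Levi-nondegenerate hypersurfaces of the same
signature $\ell>0$ is either a local embedding or sends an open set into the
target.  We prove the conjecture in every codimension when the target is a
hyperquadric.  For general real-analytic targets the conjecture is false,
already in codimension one.  We prove that it can fail only where the mapping
collapses a subvariety of codimension at most $\ell$, and that this bound is
sharp.  In particular, it holds for all finite mappings.  Finally, we give
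criteria for the existence and nonexistence of counterexamples in terms of the
sign of the Chern--Moser tensor of the target on null vectors.
\end{abstract}

\maketitle

\section{Introduction} \label{section:intro}

The coefficients of a real formal power series on $\C^n$,
\begin{equation}
r(Z,\bar{Z}) = \sum_{\alpha,\beta} c_{\alpha\beta} Z^\alpha \bar{Z}^\beta ,
\end{equation}
form a Hermitian matrix.  We write $\rank r$ for its rank and $\ngt r$ for its
number of negative eigenvalues.  Both are defined as suprema over the finite
principal submatrices.  Grundmeier, Lebl, and Vivas \cite{GLV} deduced from
Green's hyperplane restriction theorem \cite{Green} that if $r$ vanishes on a
hyperquadric not equivalent to a sphere, then $\rank r$ is bounded in terms of
$\ngt r$.  Their idea is that such a hyperquadric contains many planes, and on
each plane the negative part of $r$ determines the positive part.  They also
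showed that the bound fails for other hypersurfaces.  Our first result is that
it survives for the leading part of $r$.

Fix $n$ and $\ell$ with $1 \leq \ell \leq \frac{n-1}{2}$.  Write
$Z=(z,w) \in \C^{n-1}\times\C$ and $z=(x,y) \in \C^{n-1-\ell}\times\C^\ell$.
Let $\langle\cdot,\cdot\rangle$ be the Hermitian product with
$\langle z,z\rangle = \norm{x}^2-\norm{y}^2$, and put
\begin{equation}
\rho_0 := \Im w + \langle z,z\rangle , \qquad \bH^n_\ell := \{ \rho_0 = 0 \} .
\end{equation}
Give $z,\bar z$ weight one and $w,\bar w$ weight two.  The \emph{leading form}
$r_0$ of a nonzero series $r$ is the sum of its terms of least weight.

\begin{thm} \label{thm:forms}
Let $\rho$ be a real formal power series with leading form $\rho_0$, and let
$r$ be a nonzero real multiple of $\rho$ with $B = \ngt r < \infty$.  Then
$B \geq \ell+1$, and $\rank r_0$ is bounded by a constant depending only on
$n$, $\ell$, and $B$.  If $B = \ell+1$, then
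\begin{equation}
r_0 = c \abs{h}^2 \rho_0
\end{equation}
for a real constant $c$ and a holomorphic polynomial $h$.
\end{thm}

We use Theorem~\ref{thm:forms} to study a Hopf lemma for holomorphic mappings.
A smooth real hypersurface $M \subset \C^n$ has \emph{signature} $\ell$ if its
Levi form is nondegenerate, with $\ell$ eigenvalues of one sign and at least
$\ell$ of the other.  Let $M'\subset\C^N$ be a second hypersurface, and let
$\rho$ and $\rho'$ be defining functions.  By a holomorphic mapping
$F \colon M \to M'$ we mean one defined on a connected neighborhood of $M$ in
$\C^n$ that takes $M$ into $M'$.  Then
\begin{equation} \label{eq:mult}
\rho' \circ F = a \rho
\end{equation}
for a real function $a$.  The mapping is \emph{transversal} at $p \in M$ if
$a(p) \neq 0$, and \emph{totally degenerate} if $\rho'\circ F \equiv 0$.  When
$M$ is Levi-nondegenerate, a transversal mapping is a local embedding.

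For strictly pseudoconvex hypersurfaces, the classical Hopf lemma shows that
every nonconstant $F$ is transversal.  The analogue in positive signature goes
back to Baouendi and Huang \cite{BH}; see \cite{HZ:trans, HZhu} for the
following formulation.

\begin{conj}[Baouendi--Huang]
Let $M \subset \C^n$ and $M' \subset \C^N$, $n<N$, be connected real-analytic
hypersurfaces of the same signature $\ell \geq 1$.  Then a holomorphic mapping
$F \colon M \to M'$ is either a local CR embedding or totally degenerate.
\end{conj}

Baouendi and Huang proved this statement when both hypersurfaces are
hyperquadrics.  Baouendi, Ebenfelt, and Rothschild \cite{BER} showed that a
mapping that is not totally degenerate is transversal on a dense open subset
of $M$, so the question concerns the exceptional points.  Ebenfelt and Son
\cite{ES} obtained transversality at all points for finite mappings, for $N$
up to roughly $2n$.  When $M$ is smooth and $M'$ is a hyperquadric, the
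conjecture was proved by Huang and Zhang for $N=n+1$ \cite{HZ:cm} and for
$N-n < \frac{n-1}{2}$ \cite{HZ:trans}, and by Huang and Zhu \cite{HZhu} for
$N-n<n-1$.  To our knowledge, the last result is the strongest to date.
Counting negative eigenvalues rather than rank allows us to remove the
condition on the codimension.

\begin{thm} \label{thm:quadric}
Let $M \subset \C^n$ be a smooth hypersurface of signature $\ell \geq 1$, and
let $N \geq n$ be arbitrary.  A holomorphic mapping
$F \colon M \to \bH^N_\ell$ is either transversal at every point or totally
degenerate.  The same alternative holds for formal mappings at a point of $M$.
\end{thm}

For general targets the conjecture is false.  The mapping
\begin{equation} \label{eq:first}
(z_1,z_2,z_3) \mapsto (z_1,\, z_1z_2,\, z_1z_3,\, 0)
\end{equation}
takes the hyperquadric $\abs{z_2}^2+\abs{z_3}^2-\abs{z_1}^2=1$ into the
hypersurface
\begin{equation}
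\Im \zeta_4 + \abs{\zeta_2}^2+\abs{\zeta_3}^2
-\abs{\zeta_1}^2-\abs{\zeta_1}^4 = 0 .
\end{equation}
Both have signature one, and \eqref{eq:mult} holds with $a = \abs{z_1}^2$.
This mapping collapses a subvariety, and its image lies in a Segre variety of
the target.  We prove that every counterexample has these two features.

\begin{thm} \label{thm:general}
Let $M \subset \C^n$ and $M' \subset \C^N$ be real-analytic hypersurfaces of
the same signature $\ell \geq 1$.  Suppose that a holomorphic mapping
$F \colon M \to M'$ is not transversal at $p$.  Then $F$ takes a neighborhood
of $p$ into the Segre variety of $M'$ at $F(p)$, and the germ at $p$ of the
fiber $F^{-1}(F(p))$ is the common zero set of $\ell$ holomorphic functions.
In particular,
\begin{equation} \label{eq:fiber}
\dim_p F^{-1}(F(p)) \geq n-\ell .
\end{equation}
\end{thm}

Thus the conjecture holds for finite mappings, whatever the target and the
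codimension.  Equality in \eqref{eq:fiber} occurs for all $n$ and $\ell$, and
Theorems \ref{thm:quadric} and \ref{thm:general} both fail for targets of
signature $\ell+1$.  The examples are in section~\ref{section:construct}.

It remains to ask which targets admit counterexamples.  Center the coordinates
$(\zeta,\omega)$ at $p' \in M'$ so that $M'$ is in Chern--Moser normal form
\cite{CM}:
\begin{equation} \label{eq:cm}
\Im \omega + \langle \zeta,\zeta\rangle + S(\zeta,\bar\zeta)
+ \text{(terms of higher weight)} = 0 .
\end{equation}
Here $\langle\cdot,\cdot\rangle$ has $\ell$ negative eigenvalues, and $S$, of
bidegree $(2,2)$, is the Chern--Moser tensor.  A vector $v \neq 0$ is
\emph{null} if $\langle v,v\rangle=0$.

\begin{thm} \label{thm:sign}
Let $M' \subset \C^N$ be real-analytic of signature $\ell \geq 1$, let
$p' \in M'$, and let $2\ell+1 \leq n < N$.  Consider germs of holomorphic
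mappings $F \colon (M,p) \to (M',p')$, where $M$ ranges over the real-analytic
hypersurfaces of signature $\ell$ in $\C^n$.
\begin{enumerate}[(i)]
\item If $S(v,\bar v)<0$ for some null vector $v$, then some such $F$ is
neither transversal at $p$ nor totally degenerate.
\item If $S(v,\bar v)>0$ for every null vector $v$, then every such $F$ is
transversal at $p$ or totally degenerate.
\end{enumerate}
\end{thm}

When $S=0$ at $p'$, both behaviors occur; compare Theorem~\ref{thm:quadric}
with Example~\ref{example:umbilic}.

Several of our tools come from earlier work.  The restriction method in
sections \ref{section:systems} and \ref{section:forms} is that of \cite{GLV}.
For polynomial multiples of $\rho_0$ itself, the equality case of
Theorem~\ref{thm:forms} also follows from the super-rigidity theorem of
\cite{BH}.  Proofs of super-rigidity through linear subspaces are due to Ng
\cite{Ng}; see also Gao and Ng \cite{GN}.  Weighted rescaling was applied to
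the transversality problem in \cite{HZ:trans}.  The sign of $S$ on null
vectors was introduced as an obstruction to embeddings by Huang and Zhang
\cite{HZ:mono}.


\section{The basic setup} \label{section:setup}

If $r = \norm{f}^2-\norm{g}^2$, where $f$ and $g$ are formal holomorphic
mappings and $g$ has $B$ components, then $\ngt r \leq B$.  Indeed, each
principal submatrix is a positive semidefinite matrix minus a matrix of rank
at most $B$.

For a real polynomial $r$, let $E(r)$ be the span of the holomorphic
polynomials $r(\cdot,\bar\Xi)$, $\Xi \in \C^n$.  This is the column space of
the coefficient matrix, so $\dim E(r) = \rank r$.  Diagonalizing the matrix
gives
\begin{equation} \label{eq:diag}
r = \norm{f}^2-\norm{g}^2 ,
\end{equation}
where $g$ has $\ngt r$ components and the components of $(f,g)$ are a basis of
$E(r)$.  For any polynomial mapping $f$, the space $E(\norm{f}^2)$ is the span
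of the components of $f$.

\begin{lemma} \label{lemma:leading}
If $r$ is a nonzero real formal power series, then $\ngt r_0 \leq \ngt r$.
\end{lemma}

\begin{proof}
Let $\nu$ be the weight of $r_0$.  For $t>0$, the matrix of
$t^{-\nu} r(tz,t^2w,t\bar z,t^2\bar w)$ is obtained from that of $r$ by a
diagonal congruence, and it converges entrywise to the matrix of $r_0$ as
$t \to 0$.  Being negative definite on a fixed finite dimensional space of
finitely supported vectors is an open condition.
\end{proof}

At any point of a smooth hypersurface of signature $\ell$, we can choose
holomorphic coordinates and a defining function whose Taylor series has
leading form $\rho_0$.  We do so in both the source and the target, and we
write
\begin{equation}
F=(f,g)=(f^+,f^-,g) \in \C^{N-1-\ell}\times\C^\ell\times\C, \qquad F(0)=0 .
\end{equation}
The linear terms in \eqref{eq:mult} give $dg(0)=a(0)\,dw$.  The terms of
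bidegree $(1,1)$ in $z$ then give
$\langle f_z(0)z,f_z(0)z\rangle = a(0)\langle z,z\rangle$.  This is the
standard reason that $dF(0)$ is injective when $a(0)\neq0$.


\section{Restrictions of linear systems} \label{section:systems}

Let $E$ be a finite dimensional space of polynomials on $\C^n$.  For an affine
$m$-plane $L$, let $E|_L$ be the space of restrictions.  The condition
$\dim E|_L \leq k$ is Zariski closed in $L$.  If it holds for a Zariski dense
family of $m$-planes, then it holds for all of them.

We need the following consequence of Green's theorem.  It is
\cite[Lemma 5.6]{GLV}, applied to the squared norm of a basis of $E$.

\begin{thm}[Grundmeier--Lebl--Vivas] \label{thm:glv}
For $1 \leq m < n$ there is a function $K_{m,n}$ with the following property.
If $\dim E|_L \leq k$ for every affine $m$-plane $L$, then
$\dim E \leq K_{m,n}(k)$.
\end{thm}

We also need the first values of Green's bound together with the case of
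equality, and we include a direct proof.  Let $\sP_1$ be the space of
polynomials of degree at most one.

\begin{lemma} \label{lemma:small}
Let $n \geq 2$, and let $k$ be the maximum of $\dim E|_H$ over all affine
hyperplanes $H$.  Suppose $\dim E > k$.  Then $k \geq n$.  If $k=n$, then
$E = h\sP_1$ for some polynomial $h$.
\end{lemma}

\begin{proof}
Dividing by the greatest common divisor $h$ of $E$ changes neither $k$ nor
$\dim E$, so assume $h=1$.  Put $j = \dim E-k \geq 1$, and let $\sH$ be the
Zariski open set of hyperplanes with $\dim E|_H=k$.  The set
\begin{equation}
I = \{ (H,[e]) \in \sH\times\bP E : e|_H=0 \}
\end{equation}
is a $\bP^{j-1}$-bundle over $\sH$, so $\dim I = n+j-1$.  A nonzero polynomial
vanishes on only finitely many hyperplanes, so $I \to \bP E$ has finite
fibers.  Hence $n+j-1 \leq k+j-1$.

Suppose $k=n$.  Then $I \to \bP E$ is dominant, and a general member of $E$
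has a factor of degree one.  Homogenizing to the largest degree that occurs in
$E$ gives a linear system on $\bP^n$ without fixed components.  By Bertini's
theorem, its general member is irreducible unless the associated rational
mapping $\Phi$ has a curve as its image.

Suppose the image is a curve.  Each $H \in \sH$ maps into a hyperplane section
of that curve, and hence to a point.  Since $n \geq 2$, two general points lie
on a common $H \in \sH$.  Thus $\Phi$ is constant, contradicting
$\dim E \geq 2$.  A general member of $E$ is therefore irreducible, and so has
degree one.  As $\dim E \geq n+1$, we obtain $E=\sP_1$.
\end{proof}

\begin{cor} \label{cor:small}
Let $1 \leq m<n$, and suppose $\dim E|_L \leq k$ for every affine $m$-plane
$L$.  If $k \leq m$, then $\dim E \leq k$.  If $k=m+1$, then
$\dim E \leq n+1$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lemma:small} to $E|_{L'}$ for an $(m+1)$-plane $L'$.  We get
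$\dim E|_{L'} \leq k$ in the first case and $\dim E|_{L'} \leq m+2$ in the
second.  Repeat until $L'=\C^n$.
\end{proof}


\section{Restrictions of Hermitian forms} \label{section:forms}

We first treat polynomial multiples of $\rho_0$.  The argument follows
\cite[Lemma 6.2]{GLV}, where the restriction bound is applied to the positive
part of the form.  Applying it to both parts at once makes the first case
sharp.

\begin{prop} \label{prop:poly}
Let $r$ be a nonzero real polynomial divisible by $\rho_0$, with
$\ngt r \leq B$.  Then $B \geq \ell+1$ and $\rank r \leq K_{\ell,n}(B)$.  If
$B=\ell+1$, then $r=c\abs{h}^2\rho_0$ for a real constant $c$ and a
holomorphic polynomial $h$.
\end{prop}

\begin{proof}
Put $P=\bigl(x,\frac{w+i}{2}\bigr)$ and $Q=\bigl(y,\frac{w-i}{2}\bigr)$, so
that $\rho_0=\norm{P}^2-\norm{Q}^2$.  The components of $(P,Q)$ are
homogeneous coordinates on $\bP^n$.  As $V$ ranges over the
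$(n-\ell)\times(\ell+1)$ matrices, the planes $L_V=\{P=VQ\}$ fill a chart of
the Grassmannian of $\ell$-planes.  We discard those that lie at infinity.

Since $n-\ell \geq \ell+1$ and the unitary group is Zariski dense in the space
of square matrices, the $V$ with orthonormal columns are Zariski dense.  For
such $V$ we have $L_V \subset \bH^n_\ell$.  Write $r$ as in \eqref{eq:diag}
and let $E=E(r)$.  On $L_V$ we have $\norm{f}^2=\norm{g}^2$, so the
restrictions of $f$ and $g$ span the same space.  By density,
\begin{equation} \label{eq:planes}
\dim E|_L \leq B \qquad \text{for every affine $\ell$-plane $L$.}
\end{equation}
Theorem~\ref{thm:glv} gives the bound on the rank.

For general $\Xi$, the polynomial $r(\cdot,\bar\Xi)$ is a nonzero element of
$E$ that vanishes on the hyperplane $\{\rho_0(\cdot,\bar\Xi)=0\}$.  These
hyperplanes form a Zariski dense family.  Lemma~\ref{lemma:small} therefore
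applies, and it shows that $\dim E \geq n+1$, with equality only if
$E=h\sP_1$.

If $B \leq \ell$, then \eqref{eq:planes} and Corollary~\ref{cor:small} give
$\dim E \leq \ell$, a contradiction.  If $B=\ell+1$, they give
$\dim E \leq n+1$, so $E=h\sP_1$.  By \eqref{eq:diag}, $r=\abs{h}^2s$, where
$s$ has degree at most one in each of $Z$ and $\bar Z$.  The irreducible
polynomial $\rho_0$ divides neither $h$ nor $\bar h$.  Hence it divides $s$,
and the quotient is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
If $r=a\rho$, then $r_0=a_0\rho_0$.  By Lemma~\ref{lemma:leading},
$\ngt r_0 \leq B$.  Apply Proposition~\ref{prop:poly} to $r_0$.
\end{proof}


\section{Mappings into hyperquadrics} \label{section:quadric}

The defining function of $\bH^N_\ell$ has exactly the $\ell+1$ negative
eigenvalues that Theorem~\ref{thm:forms} requires.  The point of the next
proof is that a nontransversal mapping loses one of them in passing to the
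leading form.

\begin{proof}[Proof of Theorem~\ref{thm:quadric}]
Fix $p \in M$ and choose coordinates at $p$ as in section~\ref{section:setup}.
After an affine automorphism of $\bH^N_\ell$, we have $F(0)=0$.  Put
\begin{equation}
r = \Im g + \norm{f^+}^2-\norm{f^-}^2 .
\end{equation}
Then $r=a\rho$ as formal power series.  If $F$ is holomorphic, then $r$ is
real-analytic, so $F$ is totally degenerate precisely when the series $r$ is
zero.  For a formal mapping this is the definition.  Suppose that $r \neq 0$
and $a(0)=0$.

Since $4\Im g=\abs{g+i}^2-\abs{g-i}^2$, we have $\ngt r \leq \ell+1$.
Theorem~\ref{thm:forms} gives $r_0=c\abs{h}^2\rho_0$.  Thus
$a_0=c\abs{h}^2$, and $a(0)=0$ forces $h(0)=0$.  It follows that
$r_0(Z,0)=0$.  On the other hand, $r(Z,0)=g(Z)/2i$.  Every term of $g$
therefore has weight strictly greater than the weight of $r_0$.

Consequently $r_0$ is also the leading form of $\norm{f^+}^2-\norm{f^-}^2$.
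Lemma~\ref{lemma:leading} gives $\ngt r_0 \leq \ell$, which contradicts
Proposition~\ref{prop:poly}.
\end{proof}

\begin{remark}
The number of components of $f^+$ plays no role.  The theorem thus remains
true when $f^+$ is a holomorphic mapping into a Hilbert space.
\end{remark}


\section{Real-analytic targets} \label{section:general}

In this section we prove Theorem~\ref{thm:general}.  The function
$r=\rho'\circ F$ may now have infinitely many negative eigenvalues.  We still
restrict to subvarieties on which a form has a sign, namely $\{x=0\}$ for the
source and $\{f^-=0\}$ for the target, but we count dimensions of varieties
instead of ranks.

Choose Chern--Moser coordinates \cite{CM} at $p$ and at $F(p)$:
\begin{equation} \label{eq:normal}
\rho = \Im w+\langle z,z\rangle+\phi(z,\bar z,\Re w), \qquad
\rho' = \Im \omega+\langle \zeta,\zeta\rangle+\phi'(\zeta,\bar\zeta,\Re\omega).
\end{equation}
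We use only that $\phi$ converges and that each of its terms has degree at
least two in $z$ and at least two in $\bar z$, and likewise for $\phi'$.  The
Segre varieties at the origins are $\{w=0\}$ and $\{\omega=0\}$.  Polarizing
\eqref{eq:mult} gives
\begin{equation} \label{eq:polar}
\rho'\bigl(F(Z),\overline{F(\Xi)}\bigr) = a(Z,\bar\Xi)\,\rho(Z,\bar\Xi) ,
\end{equation}
and setting $\Xi=0$ gives
\begin{equation} \label{eq:g}
g(Z) = w\,a(Z,0) .
\end{equation}

By a \emph{curve} we mean a nonconstant holomorphic germ
$(\C,0)\to(\C^n,0)$.  We use two standard facts about analytic sets
\cite{Chirka}.  An irreducible germ has arbitrarily small representatives in
which the complement of any proper analytic subset is connected and dense.
Also, a holomorphic function that does not vanish identically on a germ of
positive dimension does not vanish identically on some holomorphic disc in
that germ through the base point.

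The first lemma is a standard use of Segre varieties.

\begin{lemma} \label{lemma:segre}
If $g \not\equiv 0$, then the origin is an isolated point of
$F^{-1}(0)\cap\{w=0\}$.
\end{lemma}

\begin{proof}
Otherwise $F$ vanishes on a curve $\Xi(t)=(z(t),0)$.  By \eqref{eq:polar}, for
every small $t$ the germ $g$ is divisible by
\begin{equation}
\rho\bigl(Z,\overline{\Xi(t)}\bigr)
= \frac{w}{2i}+\langle z,z(t)\rangle+O(\norm{z}^2) .
\end{equation}
These germs are irreducible, and distinct values of $z(t)$ give
nonproportional linear parts.  A nonzero germ cannot have infinitely many
distinct irreducible factors.
\end{proof}

\begin{lemma} \label{lemma:sides}
The function $\rho$ takes negative values arbitrarily near the origin on every
curve in $\{x=0\}$.  If $X$ is a germ of an analytic set at the origin and
$\rho \geq 0$ on $X$, then $\dim X \leq n-1-\ell$.  If $\rho \leq 0$ on $X$,
then $\dim X \leq \ell$.
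\end{lemma}

\begin{proof}
Near the origin,
\begin{equation} \label{eq:onplane}
\rho \leq \Im w-\tfrac12\norm{y}^2 \qquad \text{on } \{x=0\}.
\end{equation}
Suppose $\rho \geq 0$ on a curve $(0,y(t),w(t))$.  The mean of $\Im w(t)$ over
a small circle is zero, so $y \equiv 0$.  Then $\Im w(t) \geq 0$, so
$w \equiv 0$, a contradiction.  If $\dim X>n-1-\ell$, then $X\cap\{x=0\}$
contains a curve, which proves the second assertion.  The third follows in the
same way from $\rho \geq \Im w+\frac12\norm{x}^2$ on $\{y=0\}$.
\end{proof}

Let $W$ be any irreducible component of the germ $\{f^-=0\}$ at the origin.
Then $\dim W \geq n-\ell$.  By \eqref{eq:normal}, we have
$r \geq \Im g+\frac12\norm{f^+}^2$ on $W$.  Since $r$ vanishes on $M$, a point
$Z \in W$ near the origin satisfies
\begin{equation} \label{eq:offM}
\Im g(Z) \geq 0 \ \text{ and } \ \bigl(\Im g(Z),f^+(Z)\bigr) \neq 0
\quad\Longrightarrow\quad \rho(Z,\bar Z) \neq 0 .
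\end{equation}

\begin{lemma} \label{lemma:collapse}
If $g$ vanishes on $W$, then $F$ vanishes on $W$.
\end{lemma}

\begin{proof}
Otherwise $W\setminus F^{-1}(0)$ is connected and dense in $W$, and $\rho$ has
no zeros there by \eqref{eq:offM}.  So $\rho \geq 0$ on $W$ or $\rho \leq 0$
on $W$.  Both cases contradict Lemma~\ref{lemma:sides}, because
$\dim W>n-1-\ell \geq \ell$.
\end{proof}

The set $W\cap\{\Im g>0\}$ avoids $M$, but it may have several components.
The next lemma uses monodromy to place them all on the same side of $M$.

We recall the fibration theorem of L\^e \cite{Le}.  Let $g$ be a holomorphic
function on a germ $W$ of an analytic set, with $g(0)=0$.  For a sufficiently
small closed ball $\overline{U}$, and then a sufficiently small disc $D$, both
centered at the origin, the mapping
\begin{equation} \label{eq:fibration}
g \colon W\cap\overline{U}\cap g^{-1}(D^*) \to D^* := D\setminus\{0\}
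\end{equation}
is a locally trivial topological fibration.  Its fibers are compact
semianalytic sets, so they have finitely many components.

\begin{lemma} \label{lemma:monodromy}
Suppose that $g$ does not vanish identically on $W$, and that there are points
of $W\cap g^{-1}(0)$ arbitrarily near the origin at which $\rho>0$.  Then near
the origin,
\begin{equation} \label{eq:side}
W\cap\{\Im g>0\} \subset \{\rho>0\} .
\end{equation}
\end{lemma}

\begin{proof}
Take $\overline U$ so small that \eqref{eq:offM} holds on
$W\cap\overline U$.  Collapse each component of each fiber of
\eqref{eq:fibration} to a point.  The result is a finite covering of $D^*$.
Let $W' \subset U\cap g^{-1}(D)$ be a neighborhood of the origin in $W$ in
which the complement of $g^{-1}(0)$ is connected and dense.  This complement
maps into a single component $\widetilde D$ of the covering.

Choose $q \in W'$ with $g(q)=0$ and $\rho(q,\bar q)>0$.  Choose a holomorphic
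disc $\delta$ in $W'$ with $\delta(0)=q$ and $g\circ\delta \not\equiv 0$.
After shrinking and reparametrizing, $\delta$ is defined for
$\abs{t}<\epsilon$, it lies in $\{\rho>0\}$, and $g(\delta(t))=t^d$.

Let $D_1^*$ be the punctured disc of radius $\epsilon^d$.  The part of
$\widetilde D$ over $D_1^*$ is connected, since $D_1^*\subset D^*$ is a
homotopy equivalence.  The disc $\delta$ induces a morphism from the covering
$t \mapsto t^d$ of $D_1^*$ to this connected covering, and such a morphism is
onto.

Now let $Z \in W'$ satisfy $\abs{g(Z)}<\epsilon^d$ and $\Im g(Z)>0$.  We have
shown that the component through $Z$ of the fiber of \eqref{eq:fibration}
meets $\delta$, where $\rho>0$.  By \eqref{eq:offM}, $\rho$ has no zeros on
that component.  Hence $\rho(Z,\bar Z)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We first show that $g \not\equiv 0$ implies $a(0) \neq 0$.

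Suppose $g \not\equiv 0$.  Fix $W$ as above, and let $C$ be an irreducible
component of $W\cap\{w=0\}$.  Then $\dim C \geq n-1-\ell \geq 1$.  By
\eqref{eq:g}, $g$ vanishes on $C$.  By Lemma~\ref{lemma:segre}, $f^+$ has no
zeros on $C\setminus\{0\}$.  Two things follow.  First, $g$ does not vanish
identically on $W$, by Lemma~\ref{lemma:collapse}.  Second, by
\eqref{eq:offM}, $\rho$ has a constant nonzero sign on the connected set
$C\setminus\{0\}$.

If this sign is negative, then Lemma~\ref{lemma:sides} gives
$n-1-\ell=\ell$.  In that case we replace $(x,y,w)$ by $(y,x,-w)$, $\rho$ by
$-\rho$, and $a$ by $-a$, which preserves the form of \eqref{eq:normal}.  We
may therefore assume that the sign is positive.  Lemma~\ref{lemma:monodromy}
now gives \eqref{eq:side}.

As $\dim W \geq n-\ell$, there is a curve $\gamma$ in $W\cap\{x=0\}$.  We claim
that $g\circ\gamma \not\equiv 0$.  Through each zero of $g$ in $W$ near the
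origin there is a disc in $W$ on which $g$ is nonconstant, and hence open.  So
each such zero is a limit of points of $W\cap\{\Im g>0\}$, and $\rho \geq 0$
there by \eqref{eq:side}.  The claim follows from the first assertion of
Lemma~\ref{lemma:sides}.

By \eqref{eq:g}, also $w\circ\gamma \not\equiv 0$.  Write
\begin{equation}
w(\gamma(t)) = bt^j+\cdots, \qquad g(\gamma(t)) = ct^k+\cdots, \qquad bc \neq 0 .
\end{equation}
There is an interval of angles $\theta$ of length $\pi/j$ on which
$\Im(be^{ij\theta})<0$.  For such $\theta$ and small $s>0$, we have $\rho<0$
at $\gamma(se^{i\theta})$ by \eqref{eq:onplane}.  By \eqref{eq:side},
$\Im g \leq 0$ at these points.  Thus $\Im(ce^{ik\theta}) \leq 0$ on the whole
interval, which forces $k \leq j$.  Comparing orders in \eqref{eq:g}, we find
$a(0) \neq 0$.

Now suppose that $F$ is not transversal at the origin.  Then $g \equiv 0$;
that is, $F$ maps into the Segre variety $\{\omega=0\}$.
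Lemma~\ref{lemma:collapse} applies to every component of $\{f^-=0\}$, so
$F^{-1}(0)=\{f^-=0\}$ as germs.
\end{proof}

We will need the result of \cite{BER} mentioned in the introduction.  It
follows quickly from the theorem.

\begin{cor} \label{cor:dense}
Let $M$ and $M'$ be as in Theorem~\ref{thm:general}.  If $F \colon M \to M'$
is not totally degenerate, then it is transversal on a dense subset of $M$.
\end{cor}

\begin{proof}
Suppose $F$ is nowhere transversal on a nonempty open subset of $M$.  That
subset lies in no proper complex analytic set, so it contains a point $q$ near
which $F$ has constant rank.  Work in a product neighborhood of $q$ given by
the rank theorem.  The fiber through $q$ has dimension at least $n-\ell$, so
$\rho$ takes both signs on it by Lemma~\ref{lemma:sides}.  The same is true of
all nearby fibers, which therefore meet $M$.  As $\rho'\circ F$ is constant on
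fibers, it vanishes near $q$, and hence identically.
\end{proof}


\section{Construction of mappings} \label{section:construct}

In the first three examples the source is the hyperquadric of signature $\ell$
defined by
\begin{equation}
\rho = \norm{x}^2-\norm{y}^2-1, \qquad (x,y)\in\C^{n-\ell}\times\C^\ell .
\end{equation}
The target is defined by
\begin{equation}
\rho' = \Im\omega+\norm{\xi}^2-\norm{\eta}^2-\psi(\eta,\bar\eta),
\qquad \eta\in\C^\ell ,
\end{equation}
where $\psi$ is plurisubharmonic and $\xi$ has more than $\ell$ components.
Such a hypersurface has signature $\ell$ everywhere.  In each case the
$\omega$ component of the mapping is zero.

\begin{example}
Take $\psi=\abs{\eta_1}^4$, $\xi=y_1x$, and
$\eta=(y_1,y_1y_2,\ldots,y_1y_\ell)$.  Then $\rho'\circ F=\abs{y_1}^2\rho$,
and $F$ collapses the hyperplane $\{y_1=0\}$, which meets the source.  So the
conjecture fails for $N=n+1$, for all $n$ and $\ell$.  The case $n=3$ is
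\eqref{eq:first}.  Note that $\ngt\rho'=\ell+2$, only one more than for the
hyperquadric.
\end{example}

\begin{example}
Take $\psi=\norm{\eta}^4$, $\xi=y\otimes x$, and $\eta=y$.  Then
$\rho'\circ F=\norm{y}^2\rho$.  The fiber through a nontransversal point is
$\{y=0\}$, so equality holds in \eqref{eq:fiber}.
\end{example}

\begin{example} \label{example:umbilic}
Take $\psi=\abs{\eta_1}^6+\abs{\eta_1}^8$, $\xi=(y_1,y_1^3x)$, and
$\eta=(y_1,y_1^3y_2,\ldots,y_1^3y_\ell)$.  Then
$\rho'\circ F=\abs{y_1}^6\rho$.  The nontransversal points are sent to the
origin, where the Chern--Moser tensor of the target vanishes.
\end{example}

\begin{example}
The signatures must be equal in Theorems \ref{thm:quadric} and
\ref{thm:general}.  With the source as above, take $\xi=y_1x$,
$\eta=(y_1,y_1y)$, and $\omega=0$.  This is a mapping into
$\bH^{n+2}_{\ell+1}$ with $a=\abs{y_1}^2$.

For Theorem~\ref{thm:general}, let the source be $\bH^n_\ell$, and put
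\begin{equation}
\rho' = \Im\omega+\norm{\xi}^2-\norm{\eta}^2-\tfrac12\abs{\tau}^2
+2\norm{\eta}^2\Im\tau-\norm{\eta}^4 .
\end{equation}
Let $\xi=(x\otimes x,y)$, $\eta=y$, $\tau=w$, and $\omega=\frac{i}{2}w^2$.
The target has signature $\ell+1$ near the origin, and
\begin{equation}
\rho'\circ F = \norm{x}^4-\bigl(\Im w-\norm{y}^2\bigr)^2
= \bigl(\norm{x}^2+\norm{y}^2-\Im w\bigr)\rho_0 .
\end{equation}
The mapping is not transversal at the origin.  It is nevertheless finite, and
its image does not lie in $\{\omega=0\}$.
\end{example}


\section{The sign of the Chern--Moser tensor} \label{section:sign}

The mapping \eqref{eq:first} is a chart of the blow-up of a Segre variety at
the origin.  The same construction can be made for any target.  With $\rho'$
as in \eqref{eq:normal}, put
\begin{equation}
\sigma := \rho'|_{\{\omega=0\}}
= \langle\zeta,\zeta\rangle+\phi'(\zeta,\bar\zeta,0) .
\end{equation}

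\begin{lemma} \label{lemma:blowup}
Let $P\subset\C^{N-1}$ be a subspace of dimension $m$ on which
$\langle\cdot,\cdot\rangle$ has $m-\ell$ positive and $\ell$ negative
eigenvalues.  Let $v \in P$ be null, and let $A\subset P$ be an affine
hyperplane that contains $v$ but not the origin.  Then
\begin{equation}
\widetilde\sigma(u,\eta) := \abs{u}^{-2}\sigma(u\eta),
\qquad (u,\eta)\in\C\times A ,
\end{equation}
extends real-analytically near $(0,v)$ and defines a smooth hypersurface
there.  Its Levi form at $(0,v)$ is the direct sum of
$S(v,\bar v)\abs{du}^2$ and a form with $m-\ell-1$ positive and $\ell-1$
negative eigenvalues.
\end{lemma}

\begin{proof}
Each term of $\phi'$ has degree at least two in $\zeta$ and in $\bar\zeta$.
Hence $\widetilde\sigma$ is real-analytic, and
\begin{equation}
\widetilde\sigma = \langle\eta,\eta\rangle
+\abs{u}^2\bigl(S(\eta,\bar\eta)+O(\abs{u})\bigr) .
\end{equation}
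Write $A=v+H$, so that $P=\C v\oplus H$.  The functional
$\langle\cdot,v\rangle$ is nonzero on $P$ and vanishes at $v$, so it is
nonzero on $H$.  Thus $d\widetilde\sigma(0,v)\neq0$, and the complex tangent
space is $\C\oplus(H\cap v^\perp)$.  On this space the Levi form is
$S(v,\bar v)\abs{du}^2+\langle d\eta,d\eta\rangle$.  Finally,
$H\cap v^\perp$ is isometric to $(P\cap v^\perp)/\C v$, which has one fewer
eigenvalue of each sign than $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
(i) Write $v=(v^+,v^-)\in\C^{N-1-\ell}\times\C^\ell$.  Choose a subspace
$P^+\subset\C^{N-1-\ell}$ of dimension $n-\ell$ containing $v^+$, and apply
Lemma~\ref{lemma:blowup} to $P=P^+\times\C^\ell$.  Since $S(v,\bar v)<0$, the
hypersurface $M=\{\widetilde\sigma=0\}\subset\C\times A\cong\C^n$ has
signature $\ell$ near $p=(0,v)$.  The mapping $F(u,\eta)=(u\eta,0)$ satisfies
$\rho'\circ F=\abs{u}^2\widetilde\sigma$.  It is neither transversal at $p$
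nor totally degenerate.

(ii) We claim that at every zero $\zeta\neq0$ of $\sigma$ near the origin,
$d\sigma \neq 0$ and the Levi form of $\sigma$ on the complex tangent space
has exactly $\ell-1$ negative eigenvalues.  Suppose the claim fails along a
sequence $\zeta_k\to0$.  After passing to a subsequence,
$\zeta_k/\norm{\zeta_k}$ converges to a null vector $v$.  Apply
Lemma~\ref{lemma:blowup} with $P=\C^{N-1}$, and write $\zeta_k=u_k\eta_k$ with
$\eta_k \in A$ and $(u_k,\eta_k)\to(0,v)$.  Since $S(v,\bar v)>0$, the Levi
form of $\widetilde\sigma$ is nondegenerate with $\ell-1$ negative eigenvalues
at $(0,v)$, and hence at nearby points.  Where $u\neq0$, the mapping
$(u,\eta)\mapsto u\eta$ is locally biholomorphic and pulls $\sigma$ back to a
positive multiple of $\widetilde\sigma$.  This contradiction proves the claim.

Suppose that $F$ is neither transversal at $p$ nor totally degenerate.  By
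Theorem~\ref{thm:general}, $g\equiv0$, so $\sigma\circ f=a\rho$.  By
Corollary~\ref{cor:dense}, there are points $q\in M$ arbitrarily near $p$ with
$a(q)\neq0$.  At such a point $f(q)\neq0$, because $d\sigma(0)=0$.  The Levi
form of $a\rho$ on the complex tangent space at $q$ has at least $\ell$
negative eigenvalues, whatever the sign of $a(q)$.  It is also the pullback of
the Levi form of $\sigma$ at $f(q)$, which has only $\ell-1$.  This
contradiction completes the proof.
\end{proof}


\end{document}
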